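\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}

\newcommand{\n}{\nabla}
\renewcommand{\L}{\mathcal L}
\renewcommand{\d}{\partial}
\renewcommand{\H}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Lag}{\mathsf L}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title[Symmetries of black holes in Lovelock and Horndeski gravity]
{Symmetries of black holes of non-zero surface gravity in Lovelock and Horndeski gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Hawking's rigidity theorem to all generally covariant Lagrangian theories of a metric and scalar fields with second order field equations, in any dimension.
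We prove that every analytic stationary black hole near a non-extremal black hole of general relativity has an exact Killing horizon, and is axisymmetric if it rotates.
At finite coupling the conclusion persists along any branch of non-extremal solutions, as long as an algebraic condition holds on the horizon.
Earlier results of Hollands--Ishibashi--Reall and Hollands--Urbiks rely on an expansion of the solution in powers of the coupling.
We use no expansion and no energy condition.
The proof has two steps.
The transport equations and the maximum principle of Petersen and R\'acz bound the failure of the Killing equation, to every order, by the radiation crossing the horizon.
A flux identity then shows that this radiation is bounded by a higher power of itself, so that it vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Hawking's rigidity theorem \cite{Haw} says that the event horizon of an analytic stationary black hole in general relativity is a Killing horizon, and that the black hole is axisymmetric if it rotates.
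The classical uniqueness theorems start from this fact, and so does the definition of the temperature of a black hole.
It is therefore a basic question whether the theorem survives a modification of Einstein's equations.

The most studied modifications are those whose field equations remain of second order.
They include the theories of Lovelock \cite{Lov} and Horndeski \cite{Hor}, in particular Einstein--scalar--Gauss--Bonnet gravity, which have a well-posed initial value problem at weak coupling \cite{KR}.
Here the question has a further meaning, because gravitational waves may travel faster than light.
Izumi \cite{Izu}, Reall, Tanahashi and Way \cite{RTW} and Reall \cite{Rea} showed that a \emph{Killing} horizon is nevertheless characteristic for all polarisations.
To apply this to a general stationary black hole one needs a rigidity theorem.

In general relativity the theorem has been extended in several directions.
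Moncrief and Isenberg \cite{MI83} treated compact lightlike hypersurfaces with closed generators, and Friedrich, R\'acz and Wald \cite{FRW} related these to black holes by taking a quotient by a time translation.
Higher dimensions were treated in \cite{HIW,MI08}, and local versions without analyticity were found in \cite{FRW,AIK}.
Petersen and R\'acz \cite{PR} removed all assumptions on the orbit structure of the generators, see also \cite{Pet}.
All these proofs start from a totally geodesic horizon.
For an event horizon this property comes from the null energy condition and the Raychaudhuri equation, an argument which fails in the theories above.

The first general result beyond Einstein's equations is due to Hollands, Ishibashi and Reall \cite{HIR}.
They allow field equations of any order, interpreted as an effective field theory: the black hole is assumed to belong to a family which can be expanded in powers of the coupling, and the proof goes order by order.
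Hollands and Urbiks \cite{HU} recently treated, also by such expansions, horizons defined by the propagation cones of the theory.
An expansion gives no information about an individual solution, about effects beyond all orders, or about branches which exist only at finite coupling.

In this paper we prove an exact rigidity theorem for individual solutions of all second order theories.
We do not even assume that the solution has a smooth horizon.
The main difficulty is a loss of derivatives.
The correction to the Raychaudhuri equation contains derivatives of the shear, so it cannot simply be absorbed by the square of the shear, however small the coupling is.

Our starting point is the idea of \cite{PR}.
For a canonically defined vector field $W$, the transverse derivatives of $\L_Wg$ satisfy damped transport equations along the generators, and a global maximum principle controls them whatever the generators do.
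We use this as an \emph{estimate}, on a horizon which is not yet known to be totally geodesic.
It shows that the solution is locally as close to a symmetric field as its shear is to zero.
We then add two observations.
First, for second order field equations all derivatives of the shear cancel from the quadratic part of the integrated constraint on the horizon.
The remaining terms are cubic, and for these a loss of derivatives is harmless.
Second, a horizon of non-zero surface gravity is a normally hyperbolic invariant manifold, so it persists under arbitrary perturbations of the metric.

Several tools are borrowed.
We use the extension of a Killing horizon to a bifurcate one \cite{RW}, the counting of boost weights familiar from work on the second law \cite{Wal,HKR}, the covariant symplectic potential \cite{IW}, and the symmetries of the principal symbol as in \cite{KR,Rea}.
The quadratic form in our flux identity is the analogue of the flux of canonical energy in \cite{HW}.
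Invariant manifolds have been used to construct horizons in \cite{Hin}.

\smallskip

Let $M$ be a connected manifold of dimension $n+1\geq3$.
A \emph{field} is a pair $\Phi=(g,\phi)$, where $g$ is a metric of signature $(-,+,\dots,+)$ and $\phi:M\to\R^d$, $d\geq0$.
A \emph{second order theory} is a Lagrangian density $\Lag(\Phi)$, given in every chart by the same smooth function of $\Phi$ and finitely many of its derivatives, whose Euler--Lagrange expression $\E(\Phi)$ contains at most second derivatives.
We fix a family $\Lag_\lambda$ of such theories, depending smoothly on coupling constants $\lambda\in\R^p$.
A \emph{solution} is a pair $(\lambda,\Phi)$ with $\Phi$ smooth and $\E_\lambda(\Phi)=0$.
We usually suppress $\lambda$.

\begin{definition}\label{def: horizon}
A \emph{horizon} $(\H,V)$ is a compact connected lightlike hypersurface $\H$ without boundary, together with a nowhere vanishing lightlike tangent vector field $V$ such that
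\[
\n_VV=V.
\]
A smooth horizon is an \emph{asymptotic Killing horizon} if $V$ has a smooth extension $W$ such that $\L_W\Phi=(\L_Wg,W\phi)$ vanishes to infinite order on $\H$.
It is a \emph{Killing horizon} if $W$ can be chosen with $\L_W\Phi=0$ near $\H$.
\end{definition}

The equation for $V$ says that the surface gravity is a non-zero constant, normalised to $1$.
Stationary and time-periodic black holes fit this definition after a quotient by a time translation.

The linearisation $\D_\Phi$ of $\E$ at $\Phi$ is formally self-adjoint.
Its principal part is thus $A^{ab}\d_a\d_b$, where the $A^{ab}=A^{ba}$ are symmetric bilinear forms on pairs consisting of a symmetric $2$-tensor and a vector in $\R^d$.
We put
\[
\sigma(\xi,\zeta):=|\det g|^{-1/2}A^{ab}\xi_a\zeta_b .
\]
At a point of a horizon, choose a lightlike vector $L$ with $g(L,V)=-1$, and let $\nu:=-g(V,\cdot)$ and $\omega:=-g(L,\cdot)$.
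Let $b$ denote a covector annihilating $V$ and $L$, and let $q$ denote a pair whose tensor part annihilates $V$ and $L$.
Define
\begin{equation}\label{eq: PQS}
\begin{gathered}
P(q):=\sigma(\nu,\nu)(\omega\otimes\omega,q),\qquad
Q(q,q):=\sigma(\nu,\omega)(q,q),\\
S(b,b):=\sigma(\nu,\nu)(\omega\otimes b+b\otimes\omega,\ \omega\otimes b+b\otimes\omega).
\end{gathered}
\end{equation}

\begin{definition}\label{def: regular}
An asymptotic Killing horizon is \emph{regular} if, at each of its points, $S$ is non-degenerate, $P\neq0$, and $Q$ is definite on $\ker P$.
\end{definition}

\begin{remark}
The condition does not depend on $L$, see Section \ref{sec: frozen}.
In general relativity, with any cosmological constant and minimally coupled scalar fields, every asymptotic Killing horizon is regular by Lemma \ref{le: Einstein}.
The definiteness of $Q$ excludes ghosts and cannot be dropped.
Indeed, the theory $\mathrm{Scal}-|d\phi^1|^2+|d\phi^2|^2$ has the solutions
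\[
g=-2\,dt\,du+2t\,du^2+\textstyle\sum_i(dx^i)^2,\qquad \phi^1=\phi^2=\epsilon\sin u,
\]
with $u$ and $x^i$ periodic, and $V=\d_u$ does not preserve $\phi$ on $\{t=0\}$ unless $\epsilon=0$.
\end{remark}

Our first main result concerns smooth solutions.
Closeness of fields always refers to the $C^\infty$ topology on a fixed compact neighbourhood of the reference horizon.

\begin{thm}[Existence of an asymptotic Killing horizon]\label{thm: asymptotic}
Let $(\lambda_0,\Phi_0)$ be a solution with a regular asymptotic Killing horizon $(\H_0,V_0)$.
Then every solution $(\lambda,\Phi)$ sufficiently close to $(\lambda_0,\Phi_0)$ has exactly one horizon $(\H,V)$ close to $(\H_0,V_0)$, and this is a regular asymptotic Killing horizon.
In particular, $\H$ is smooth and totally geodesic.
\end{thm}

Theorem \ref{thm: asymptotic} is proved in Section \ref{sec: asymptotic}.
For analytic solutions, as considered in \cite{Haw,HIW,HIR}, it yields our second main result.

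\begin{thm}[Existence of a Killing vector field]\label{thm: Killing}
If the field $\Phi$ in Theorem \ref{thm: asymptotic} is real analytic, then $(\H,V)$ is a Killing horizon.
\end{thm}

Now let $M=\R_\tau\times Y$ and $T=\d_\tau$.
A field is \emph{stationary} if it is invariant under $T$.
A \emph{stationary horizon} is a $T$-invariant pair $(\H,V)$ with $V\tau>0$ which descends to a horizon in $(\R/\mathbb Z)\times Y$.
The event horizons of the non-extremal Kerr and Myers--Perry solutions and of black rings are examples.

\begin{cor}[Stationary implies axisymmetric]\label{cor: axisymmetry}
Let $(\lambda_0,\Phi_0)$ be a stationary solution with a regular stationary Killing horizon, and let $(\lambda,\Phi)$ be an analytic stationary solution sufficiently close to it.
Then $\Phi$ has a stationary Killing horizon $(\H,V)$, whose Killing vector field is
\[
W=cT+Z,\qquad c>0.
\]
Here $Z$ lies in the Lie algebra of a torus $\mathbb T^N$ which acts effectively on a neighbourhood of $\H$, preserves $\Phi$ and commutes with $T$.
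If $T$ is not everywhere tangent to the generators, then $N\geq1$.
If $M$ is simply connected, all these vector fields extend to Killing vector fields on $M$ which preserve $\phi$.
\end{cor}

Taking for $\Lag_{\lambda_0}$ the Lagrangian of general relativity, we obtain the rigidity theorem for weakly coupled Lovelock and Horndeski gravity.
But $\lambda_0$ need not be small.
For instance, add a term $\lambda f(\phi)\,\mathrm{GB}$ in four dimensions, where $\mathrm{GB}$ is the Gauss--Bonnet invariant and $f'(0)=0$.
Then the Kerr solution with $\phi=0$ has the principal symbol of general relativity for every $\lambda$, so the corollary covers scalarised black holes \cite{DY,Sil} bifurcating from it.
More generally, the conclusion propagates along branches.

\begin{cor}[Branches of solutions]\label{cor: branches}
Let $(\lambda_\epsilon,\Phi_\epsilon)$, $\epsilon\in[0,1]$, be solutions with compact connected lightlike hypersurfaces $\H_\epsilon$, generated by vector fields $X_\epsilon$ with $\n_{X_\epsilon}X_\epsilon=\kappa_\epsilon X_\epsilon$ for positive functions $\kappa_\epsilon$.
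Assume that these data are smooth and depend continuously on $\epsilon$ in $C^\infty$, and that $\H_0$ is an asymptotic Killing horizon.
Then there is an $\epsilon_*\in[0,1]$ such that $\H_\epsilon$ is an asymptotic Killing horizon for all $\epsilon\leq\epsilon_*$, and either $\epsilon_*=1$ or $\H_{\epsilon_*}$ is not regular.
For $\epsilon\leq\epsilon_*$, it is a Killing horizon whenever $\Phi_\epsilon$ is analytic.
\end{cor}

Let us state what is not proved here.
We do not treat extremal horizons, nor strongly coupled solutions which cannot be reached from a regular Killing horizon as in Corollary \ref{cor: branches}.
For solutions which are only smooth, we solve the Killing equation to infinite order on the horizon but not in a neighbourhood of it.

Section \ref{sec: asymptotic} contains the proof of Theorem \ref{thm: asymptotic}.
Theorem \ref{thm: Killing} and the corollaries are deduced in Section \ref{sec: Killing}.
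The algebraic facts about the principal symbol are collected in the Appendix.

\section{Existence of an asymptotic Killing horizon}\label{sec: asymptotic}

To prove Theorem \ref{thm: asymptotic}, it suffices to take a sequence of solutions $(\lambda_j,\Phi_j)\to(\lambda_0,\Phi_0)$ and to verify the assertions for large $j$.
We fix such a sequence.
Our convention for the curvature is $R(X,Y)=[\n_X,\n_Y]-\n_{[X,Y]}$.

\subsection{Persistence of the horizon}

We use the following form of the invariant manifold theorem, see \cite{Fen} and \cite[Thm.~4.1]{HPS}.

\begin{thm}[Fenichel \& Hirsch--Pugh--Shub]\label{thm: HPS}
Let $\mathcal Z$ be a smooth vector field and $\Lambda$ a compact invariant $C^1$ submanifold without boundary.
Assume that there is a continuous invariant splitting $T\Lambda\oplus E^s\oplus E^u$ along $\Lambda$, such that the linearised flow contracts $E^s$ and expands $E^u$ exponentially, and grows at most polynomially on $T\Lambda$ in both time directions.
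Then $\Lambda$ is smooth and has a neighbourhood $O$ with the following property.
If $\mathcal Z_j\to\mathcal Z$ in $C^\infty$ and $r\geq1$, then for large $j$ the union $\Lambda_j$ of all complete orbits of $\mathcal Z_j$ in $O$ is a $C^r$ submanifold, and $\Lambda_j\to\Lambda$ in $C^r$.
\end{thm}

\begin{lemma}\label{le: persistence}
Let $(\H,V)$ be a totally geodesic horizon of class $C^3$ of a smooth metric $g$.
Then it is smooth.
If $g_j\to g$ in $C^\infty$, then for large $j$ the metric $g_j$ has exactly one horizon $(\H_j,V_j)$ with $V_j(\H_j)$ in a fixed neighbourhood of $V(\H)\subset TM$.
For each $r$ it is of class $C^r$ when $j$ is large, and converges to $(\H,V)$ in $C^r$.
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the vector field on $TM$ whose orbits are the velocities of the curves $c(s)$ with $\n_{\dot c}\dot c=\dot c$.
Then $\Lambda:=V(\H)$ is invariant.
The linearised flow along $\Lambda$ acts on pairs $(J,J')$ by
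\[
J''=J'+R(V,J)V,
\]
where the prime denotes $\n_V$.
We examine it step by step.
\begin{itemize}
\item The quantity $g(J',V)$ is multiplied by $e^{2s}$.
\item If it vanishes, then $g(J,V)$ is multiplied by $e^s$.
\item If both vanish, then $J,J'\in T\H$. As $\H$ is totally geodesic, $R(V,J)V$ is a multiple of $V$. So the norm of $J'$ in the Riemannian bundle $T\H/\R V$ is multiplied by $e^s$.
\item The subbundle $F$ on which these three quantities vanish is the tangent bundle along $\Lambda$ of the invariant manifold $\{(1+f)V\}$. On this manifold $f'=-f-f^2$, so $F/T\Lambda$ is contracted by $e^{-s}$.
\item The flow of $V$ preserves $V$ and is isometric on $T\H/\R V$, so it grows at most linearly on $T\Lambda$.
\end{itemize}
Because of the gaps between these rates, $F$ has a continuous invariant complement $E^u$, and $T\Lambda$ has a continuous invariant complement $E^s$ in $F$.
Hence Theorem \ref{thm: HPS} applies.

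The manifold $\Lambda_j$ projects diffeomorphically onto a hypersurface $\H_j$.
Being invariant, it is the graph of a tangent vector field $V_j$ with $\n_{V_j}V_j=V_j$.
The bounded function $g_j(V_j,V_j)$ is multiplied by $e^{2s}$ along the flow $\varphi_s$ of $V_j$, so it vanishes.
It follows as above that
\[
g_j(d\varphi_sX,V_j)=e^s g_j(X,V_j),\qquad X\in T\H_j.
\]
For large $j$ we have $|d\varphi_s|\leq Ce^{s/2}$ for $s\geq0$, by the $C^1$ convergence and submultiplicativity.
Thus $g_j(X,V_j)=0$, and $\H_j$ is lightlike.
Any other horizon in $O$ is a union of complete orbits, so it lies in $\Lambda_j$ and coincides with it.
\end{proof}

An asymptotic Killing horizon is totally geodesic, because $\L_Wg(X,X)=2g(\n_XV,X)$ for $X\in T\H$.
So Lemma \ref{le: persistence} provides horizons $(\H_j,V_j)$ of our fields $\Phi_j$.
From now on we omit the index $j$.
Statements hold for large $j$, and constants do not depend on $j$.
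Each statement involves finitely many derivatives, so the finite differentiability of $\H_j$ causes no difficulty.

\subsection{The null time function}\label{sec: time function}

We adapt the construction used in \cite[Sec.~2.1]{PR} to a horizon which need not be totally geodesic.
The endomorphism $\n V$ of $T\H$ fixes $V$ and induces the null Weingarten map $K$ on $T\H/\R V$.
Since $K\to0$ as $j\to\infty$, we may assume that $|K|\leq\frac14$.
Then $1$ is a simple eigenvalue of $\n V$, and there is a unique one-form $\omega$ on $\H$ with
\[
\omega(V)=1,\qquad \omega(\n_XV)=\omega(X)\quad\text{for all }X\in T\H .
\]
Let $L$ be the lightlike vector field along $\H$ with $g(L,\cdot)=-\omega$ on $T\H$.
The map $(t,x)\mapsto\exp_x(tL)$ identifies $U=[-t_0,t_0]\times\H$ with a neighbourhood of $\H$.
We extend $\omega$ and $V$ to $U$ independently of $t$, call the extension of $V$ by the name $W$, and put
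\[
\psi:=\L_W\Phi .
\]

A \emph{flow box} is a chart $(u,x^2,\dots,x^n)$ of $\H$, ranging over a cube, in which $V=\d_u$.
Together with $t$ it gives a chart of $U$, in which $\psi=\d_u\Phi$.
We cover $\H$ by finitely many flow boxes converging to flow boxes of $V_0$.
In these charts $\Phi_j\to\Phi_0$ in every $C^r$, and all norms are taken in them.

\begin{lemma}\label{le: metric}
In a flow box we have $\omega=du+\omega_i\,dx^i$ and
\begin{equation}\label{eq: metric}
g=-2\,dt\,\omega+2t\,du^2+\alpha\,(t\,du)^2+2\beta_i\,(t\,du)\,dx^i+\gamma_{ik}\,dx^idx^k,
\end{equation}
where
\begin{equation}\label{eq: beta}
\beta_i+\d_u\omega_i=2\omega_i\quad\text{at }t=0.
\end{equation}
If $W'$ is an extension of $V$ such that $\L_{W'}\Phi$ vanishes to infinite order on $\H$, or vanishes near $\H$, then so does $W'-W$.
\end{lemma}

\begin{proof}
As $\d_t$ is geodesic and lightlike, $g(\d_t,X)$ is independent of $t$ for each coordinate vector field $X$.
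Hence $g(\d_t,\cdot)=-\omega$ on $U$.
At $t=0$ we have $g_{uu}=g_{ui}=0$ and $\d_tg_{uu}=-2g(\d_t,\n_VV)=2$.
This gives \eqref{eq: metric}.
Moreover,
\[
\omega_i=-g(\n_{\d_i}\d_u,\d_t)=\tfrac12(\d_tg_{ui}-\d_ug_{ti})=\tfrac12(\beta_i+\d_u\omega_i)
\]
at $t=0$, which is \eqref{eq: beta}.

The flow of $W'$ preserves $\H$, $V$ and the $1$-jet of $g$ along $\H$, and therefore $L$.
So $X:=[W',\d_t]$ vanishes on $\H$.
Applying $\L_{W'}$ to $\n_{\d_t}\d_t=0$ gives
\[
\n_{\d_t}X+\n_X\d_t=-(\L_{W'}\n)(\d_t,\d_t).
\]
Together with $[W'-W,\d_t]=X$, this is a linear system of ordinary differential equations in $t$ with zero initial data.
The last assertion follows.
\end{proof}

We write
\[
\psi=-2\,\d_u\omega_i\,dt\,dx^i+a\,(t\,du)^2+2b_i\,(t\,du)\,dx^i+q,
\qquad (a,b,q):=\d_u\big(\alpha,\beta,(\gamma,\phi)\big).
\]
Let $a^{(k)},b^{(k)},q^{(k)}$ be the coefficients of $t^k$ in the Taylor series at $t=0$.
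We group them into \emph{levels}
\[
\Psi_0:=(q^{(0)},b^{(0)},\L_V\omega),\qquad
\Psi_k:=(q^{(k)},b^{(k)},a^{(k-1)}),\quad k\geq1 .
\]
Here $q^{(0)}=(2K,V\phi)$ measures the radiation crossing the horizon, and $b^{(0)}=(2-\d_u)\L_V\omega$ by \eqref{eq: beta}.

Let $\|\psi\|_m$ be the supremum over $\H$ of all derivatives of $\psi$ of order at most $m$, including the transverse ones.
By Lemma \ref{le: metric}, applied to $\Phi_0$,
\begin{equation}\label{eq: small}
\|\psi\|_m\to0\quad\text{as }j\to\infty
\end{equation}
for each $m$.
We write $O(\psi^p)$ for a quantity on $\H$ each of whose $C^r$ norms is at most $C\|\psi\|_m^p$, for some $C$ and $m$ depending on $r$.

\subsection{The frozen fields}\label{sec: frozen}

Call a field on $U$ \emph{adapted} if $g(W,\cdot)=-dt$ and $\d_tg(W,W)=2$ along $\H$.
These conditions are affine.
We call $h$ a \emph{variation} if it satisfies the corresponding linear conditions.
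In a flow box this means that its tensor part is a quadratic form in
\[
t\,du,\quad dt,\quad dx^i
\]
with smooth coefficients.
We write $q(h)$ for the pair formed by the components $h_{ik}$ and the scalar part of $h$.
The field $\Phi$ is adapted, and $\psi$ is a variation.

In a flow box, define the \emph{frozen field} by $\Phi_*(t,u,x):=\Phi(t,0,x)$, componentwise.
It is adapted and invariant under $W$, but need not solve the field equations.
The difference $\Phi-\Phi_*$ is a variation with $\d_u(\Phi-\Phi_*)=\psi$, so all its derivatives along $\H$ are $O(\psi)$.

What follows applies to any adapted field $\Phi_*$ which is independent of $u$.
Such a field is defined for all $u\in\R$.
As in \cite{RW}, put
\[
v:=e^u,\qquad \rho:=te^{-u}.
\]
Then
\begin{equation}\label{eq: Kruskal}
-2\,dt\,du+2t\,du^2=-2\,d\rho\,dv,\qquad t\,du=\rho\,dv,\qquad dt=v\,d\rho+\rho\,dv .
\end{equation}
Hence $\Phi_*$, and every variation independent of $u$, extends smoothly across $v=0$.
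The extension is invariant under the boosts $(v,\rho)\mapsto(cv,\rho/c)$, $c>0$, and $g_*=-2\,d\rho\,dv+\gamma_*$ at $v=\rho=0$.

The \emph{weight} of a component of $h$ in these coordinates, or of a partial derivative of a component, is the number of lower indices $v$ minus the number of lower indices $\rho$.
For upper indices the signs are reversed.
We label the components of $\E$ and of $\D_*h:=\D_{\Phi_*}h$ by the component of a test field $\hat h$ which they multiply.
Thus the $\hat h_{\rho\rho}$-equation has weight $2$, the $\hat h_{\rho i}$-equations have weight $1$, the $q(\hat h)$- and $\hat h_{v\rho}$-equations have weight $0$, and the $\hat h_{vi}$-equations have weight $-1$.

\begin{lemma}\label{le: weights}
\leavevmode
\begin{enumerate}
\item A component of positive weight of a boost invariant tensor density, smooth across $v=0$, vanishes on $\H$. This applies to $\E(\Phi_*)$.
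\item In a component of $\D_*h$ of weight $w$, the coefficient of a derivative of $h$ of weight $w'<w$ is $O(\rho^{w-w'})$. If $w'=w$, the coefficient is independent of $v$ on $\H$.
\item Let $h$ be a variation. On $\H$, its only components of non-negative weight which may be non-zero are those of $q(h)$. Its only derivatives of order at most two and positive weight which may be non-zero are
\[
\d_vq(h),\quad \d_v\d_iq(h),\quad \d_v\d_\rho h_{vi},\quad \d_v^2h_{\rho i}\quad(\text{weight }1),
\qquad \d_v^2q(h)\quad(\text{weight }2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f$ be smooth across $v=0$ with $f(cv,\rho/c,x)=c^{-w}f(v,\rho,x)$.
Then $\d_\rho^lf(v,0,x)=v^{l-w}\d_\rho^lf(1,0,x)$.
Letting $v\to0$, we see that this vanishes for $l<w$.
For $l=w=0$ it is independent of $v$.
This proves (1).
It also proves (2), since by general covariance the coefficients in question are such functions, of weight $w-w'$.

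By \eqref{eq: Kruskal}, a component of $h$ with $l$ indices $v$ and $l'$ indices $\rho$ is $O(\rho^l)$.
Its derivative $\d_v^r\d_\rho^{r'}$ vanishes on $\H$ unless $r'\geq l$, and then has weight $r-l'-(r'-l)$.
This gives (3).
\end{proof}

At $v=\rho=0$ the principal symbol of $\D_*$ is boost invariant, so Lemma \ref{le: symbol} applies there.
By Lemma \ref{le: weights}(2), the coefficients of weight zero have the same values along $\H$.
Thus, for $\xi=y\,d\rho+z\,dv$, they contribute to $\sigma(\xi,\xi)(h,h)$ the expression
\begin{equation}\label{eq: symbol}
2yz\,Q_*(q,q)+2\big(y^2h_{vv}-2yz\,h_{v\rho}+z^2h_{\rho\rho}\big)P_*(q)
+S_*^{ik}(yh_{vi}-zh_{\rho i})(yh_{vk}-zh_{\rho k}),
\end{equation}
where $q=q(h)$ and $P_*,Q_*,S_*$ depend only on $x$.
These are the forms \eqref{eq: PQS} of $\Phi_*$, regarded as forms on tensors over $T\H/\R V$.
Indeed, a change of $L$ in \eqref{eq: PQS} only adds coefficients of positive weight, which vanish on $\H$.
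On an asymptotic Killing horizon, $\Phi$ and $\Phi_*$ have the same jets, so Definition \ref{def: regular} is independent of $L$.

Let $P,Q,S$ be the forms \eqref{eq: PQS} of $\Phi$, with $L$ as in Section \ref{sec: time function}, and let $\mu:=\sqrt{\det\gamma}\,du\,dx$.
These objects are defined on all of $\H$, converge to those of $\Phi_0$, and differ from $P_*,Q_*,S_*,\mu_*$ by $O(\psi)$.
In formulas for the components of $\D_*h$ we omit the positive factor $\sqrt{\det\gamma_*}$.

\subsection{The transport equations}

We begin with the two constraint equations on $\H$.

\begin{lemma}\label{le: constraints}
There are $C$ and $m$ such that
\[
\sup|P(q^{(0)})|\leq C\|\psi\|_m^2,\qquad
\sup|\L_V\omega|\leq C\|q^{(0)}\|_{C^1}+C\|\psi\|_m^2 .
\]
\end{lemma}

\begin{proof}
In a flow box let $h:=\Phi-\Phi_*$.
On $\H$ we have $0=\E(\Phi)=\E(\Phi_*)+\D_*h+O(\psi^2)$.
By Lemma \ref{le: weights}(1), the components of $\D_*h$ of positive weight are $O(\psi^2)$.
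Note that $v\d_v=\d_u$ and $\d_uq(h)=q^{(0)}$ on $\H$.

By Lemma \ref{le: weights} and \eqref{eq: symbol}, the $\hat h_{\rho\rho}$-component is
\[
P_*(\d_v^2q(h))=v^{-2}(\d_u-1)P_*(q^{(0)}).
\]
So the globally defined function $f:=P(q^{(0)})$ satisfies $Vf-f=O(\psi^2)$.
At a maximum of $f^2$ we have $fVf=0$, which gives the first estimate.

In the same way, the $\hat h_{\rho i}$-component is
\[
-S_*^{ik}\,\d_v(\d_\rho h_{vk}-\d_vh_{\rho k})
\]
plus terms bounded by $C\|q^{(0)}\|_{C^1}$.
By \eqref{eq: metric} and \eqref{eq: Kruskal},
\[
h_{\rho k}=-v(\omega-\omega_*)_k,\qquad h_{vk}=\rho(\beta-\beta_*)_k-\rho(\omega-\omega_*)_k .
\]
Using \eqref{eq: beta}, we find $\d_\rho h_{vk}-\d_vh_{\rho k}=2\omega_k-\beta_{*k}$ on $\H$.
The $u$-derivative of this is $2(\L_V\omega)_k$.
Since $S_*$ is uniformly invertible, the second estimate follows.
\end{proof}

Next comes a quantitative form of the maximum principle of \cite{PR}.

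\begin{lemma}\label{le: max principle}
Let $k\geq1$, and let $\mathfrak a$ and $\mathfrak f$ be sections of $\mathrm{Sym}^2(T\H/\R V)^*\oplus\R^d$ with $\L_V\mathfrak a+k\mathfrak a=\mathfrak f$.
Then $\sup|\mathfrak a|\leq2\sup|\mathfrak f|$.
\end{lemma}

\begin{proof}
The Lie derivative of the metric of $T\H/\R V$ along $V$ is $2K$.
At a maximum of $|\mathfrak a|^2$ on the compact manifold $\H$ we therefore have
\[
0=V|\mathfrak a|^2\leq-2k|\mathfrak a|^2+4|K||\mathfrak a|^2+2|\mathfrak f||\mathfrak a|
\leq-|\mathfrak a|^2+2|\mathfrak f||\mathfrak a|. \qedhere
\]
\end{proof}

\begin{lemma}[The induction step]\label{le: induction}
There is a $j_0$, independent of $k$, such that the following holds for $j\geq j_0$ and $k\geq1$, provided that the horizon is sufficiently differentiable.
With $N_k:=\sum_{l<k}\|\Psi_l\|_{C^2}$ we have
\begin{align*}
\sup|q^{(k)}|+\sup|a^{(k-1)}|&\leq C_kN_k,\\
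\sup|b^{(k)}|&\leq C_k\big(N_k+\|q^{(k)}\|_{C^2}+\|a^{(k-1)}\|_{C^2}\big).
\end{align*}
The constant $C_k$ depends only on $k$ and on bounds for finitely many derivatives of $\Phi$ and of the flow boxes.
\end{lemma}

\begin{proof}
Fix a point of $\H$, translate $u$ so that $u=0$ there, and freeze $\Phi$.
Differentiating $\E(\Phi)=0$ in $u$ gives $\D_\Phi\psi=0$.
The coefficients of $\D_\Phi$ are functions of the $2$-jet of $\Phi$.
On $\{u=0\}$, this differs from the $2$-jet of $\Phi_*$ only in the entries $\psi$ and $\d\psi$.
Hence
\begin{equation}\label{eq: frozen equation}
\D_*\psi=\Gamma\cdot(\psi,\d\psi)\quad\text{on }\{u=0\},
\end{equation}
where $\Gamma$ is linear in the $2$-jet of $\psi$.
In particular $|\Gamma|\leq C\|\psi\|_2$ at $t=0$.

On $\{u=0\}$ we have $v=1$ and $\rho=t$.
We compare the coefficients of $t^{k-1}$ in \eqref{eq: frozen equation}.
The only quantity of level at least $k$ in the Taylor polynomial of degree $k-1$ of $(\psi,\d\psi)$ is the term $kt^{k-1}q^{(k)}$ in $\d_t\psi$.
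So the coefficient on the right is bounded by
\begin{equation}\label{eq: right side}
kC\|\psi\|_2\,|q^{(k)}|+C_kN_k,
\end{equation}
with $C$ independent of $k$.

On the left, the terms of $\psi$ of level less than $k$ contribute at most $C_kN_k$.
The remainder $h$ satisfies $h(\d_\rho,\cdot)=0$ and
\[
q(h)=(\rho v)^kq^{(k)}+O(\rho^{k+1}),\qquad
h_{vv}=\rho^2(\rho v)^{k-1}a^{(k-1)}+O(\rho^{k+2}),\qquad
h_{vi}=O(\rho^{k+1}).
\]
Consider the components of $\D_*h$ of weight zero.
By Lemma \ref{le: weights}(2), the term containing $\d_v^r\d_\rho^{r'}q(h)$ is $O(\rho^{k-\min(r,r')})$, and the term containing $\d_\rho^2h_{vi}$ is $O(\rho^k)$.
So only the two derivatives
\[
\d_v\d_\rho q(h)=kt^{k-1}X+O(\rho^k),\qquad \d_\rho^2h_{vv}=kt^{k-1}Y+O(\rho^k)
\]
contribute, where
\[
X:=(\d_u+k)q^{(k)},\qquad Y:=(k+1)a^{(k-1)}.
\]
By \eqref{eq: symbol}, their contributions to the $q(\hat h)$- and $\hat h_{v\rho}$-equations are $k$ times
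\[
2Q_*(X,\cdot)+YP_*\qquad\text{and}\qquad-2P_*(X).
\]
This linear map of $(X,Y)$ is invertible.
Indeed, if both expressions vanish, then $X\in\ker P_*$ and $Q_*(X,X)=0$, so $X=0$, and then $Y=0$.
Its inverse is bounded independently of $j$ and $k$.
With \eqref{eq: right side} we obtain the transport equation
\begin{equation}\label{eq: transport}
|(\d_u+k)q^{(k)}|+|a^{(k-1)}|\leq C\|\psi\|_2\,|q^{(k)}|+C_kN_k .
\end{equation}

Let $\mathfrak a$ be the coefficient of $t^k$ in $\psi$, with the tensor part restricted to $\ker\omega\cong T\H/\R V$.
It is defined on all of $\H$, and in a flow box it differs from $q^{(k)}$ by terms of level $k-1$.
Hence Lemma \ref{le: max principle} and \eqref{eq: transport} give
\[
\sup|\mathfrak a|\leq C\|\psi\|_2\sup|\mathfrak a|+C_kN_k,
\]
with $C$ still independent of $k$.
By \eqref{eq: small} we can choose $j_0$ so that $C\|\psi\|_2\leq\frac12$.
This bounds $q^{(k)}$, and \eqref{eq: transport} then bounds $a^{(k-1)}$.

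For the second estimate, we also remove the terms with $q^{(k)}$ and $a^{(k-1)}$ from $h$.
Then $q(h)=O(\rho^{k+1})$, $h_{vv}=O(\rho^{k+2})$ and $h_{vi}=\rho(\rho v)^kb_i^{(k)}+O(\rho^{k+2})$.
In the $\hat h_{vi}$-equations the coefficient of $\d_\rho^2q(h)$ is $O(\rho)$.
So the only contribution to the coefficient of $t^{k-1}$ comes from $\d_\rho^2h_{vi}$.
By \eqref{eq: symbol} it equals $k(k+1)S_*b^{(k)}$, and $S_*$ is uniformly invertible.
\end{proof}

\subsection{The key lemma}

The following lemma replaces the area theorem.
The essential point is that no derivative of $q^{(0)}$ appears on the left.

\begin{lemma}\label{le: flux}
There are $C$ and $m$ such that
\[
\Big|\int_\H Q(q^{(0)},q^{(0)})\,\mu\Big|\leq C\|\psi\|_m^3 .
\]
\end{lemma}

\begin{proof}
By \cite[Sec.~3]{IW}, the first variation of the Lagrangian in the direction $h$ can be written as $\E(\Phi)\cdot h+\d_a\Theta^a(\Phi,h)$.
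Here the vector density $\Theta$ is linear in $h$ and is locally and covariantly constructed from $\Phi$ and $h$.

Let $J$ be the vector bundle over $\H$ whose sections are the Taylor polynomials in $t$ of variations, up to a fixed sufficiently high degree.
In each flow box $\L_W$ acts on its sections as $\d_u$.
Integrating $-\Theta^t$ by parts along $\H$, we find for every adapted field $\Phi$ and every variation $h$ supported near $\H$
\begin{equation}\label{eq: first variation}
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\int_{t\geq0}\Lag(\Phi+\epsilon h)
=\int_{t\geq0}\E(\Phi)\cdot h+\int_\H\Pi(\Phi)\cdot h .
\end{equation}
The $J^*$-valued density $\Pi(\Phi)$ is globally defined.
In a flow box it is a smooth function of a finite jet of $\Phi$.

For our solution $\Phi$, take $h=\L_{\chi W}\Phi$, where $\chi(t)$ is a cut-off function equal to $1$ near $t=0$.
The left side of \eqref{eq: first variation} vanishes, since $\chi W$ is tangent to $\H$.
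Thus
\begin{equation}\label{eq: Noether}
\int_\H\Pi(\Phi)\cdot\psi=0 .
\end{equation}
We evaluate this integral in three steps.

\emph{Step 1: $\Pi(\Phi_*)=0$ for every adapted field $\Phi_*$ in a flow box which is independent of $u$.}
If the variation $h$ is also independent of $u$, then $\Theta(\Phi_*,h)$ is boost invariant and smooth across $v=0$.
The component $\Theta^\rho$ has weight $1$, so $\Theta^t(\Phi_*,h)=0$ on $\H$ by Lemma \ref{le: weights}(1).
Hence every term of the linear differential operator $h\mapsto\Theta^t(\Phi_*,h)|_\H$ contains a $u$-derivative.
Its coefficients are independent of $u$, so its integral vanishes for compactly supported $h$.
This proves the claim.

It follows that the linearisation $\Pi'(\Phi_*)$ annihilates all variations which are independent of $u$.
Therefore
\[
\Pi'(\Phi_*)=\F_*\circ\d_u,
\]
where $\F_*$ is a differential operator along $\H$ with coefficients independent of $u$.

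\emph{Step 2: the symmetric part of $\F_*$ is $Q_*\mu_*$.}
Let $h$ and $\hat h$ be variations with compact support in the chart.
Since second variations commute, \eqref{eq: first variation} gives
\begin{equation}\label{eq: symmetry}
\int_\H\hat h\cdot(\F_*+\F_*^\dagger)\,\d_uh=-\int_{t\geq0}\big(\hat h\cdot\D_*h-h\cdot\D_*\hat h\big),
\end{equation}
where $\dagger$ denotes the formal adjoint.
We now use that $\D_*$ is of second order.
In the coordinates $(v,\rho,x)$, write $\D_*=\d_aA^{ab}\d_b+B^a\d_a+B$.
Formal self-adjointness means that the $A^{ab}$ are symmetric, the $B^a$ are skew, and $B-B^T=\d_aB^a$.
So the right side of \eqref{eq: symmetry} equals
\[
\int_{\rho=0}\big(\hat h\cdot A^{\rho b}\d_bh-h\cdot A^{\rho b}\d_b\hat h+\hat h\cdot B^\rho h\big)\,dv\,dx .
\]
The integrand has weight $1$, and coefficients of positive weight vanish on $\H$.
In each non-zero term, the two factors formed from $h$ and $\hat h$ thus have total weight at least $1$.
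By Lemma \ref{le: weights}(3), they must be $q(\hat h)$ and $\d_vq(h)$, or $q(h)$ and $\d_vq(\hat h)$.
By \eqref{eq: symbol} and an integration by parts, the integral is
\[
2\int_\H Q_*\big(q(\hat h),\d_uq(h)\big)\,\mu_* .
\]
A differential operator is determined by its composition with $\d_u$.
We conclude that, pointwise,
\begin{equation}\label{eq: symmetric part}
\hat h\cdot(\F_*+\F_*^\dagger)h=2Q_*\big(q(\hat h),q(h)\big)\,\mu_* .
\end{equation}

\emph{Step 3: patching.}
For each of our flow boxes, let $\F_\alpha$ be the operator $\F_*$ of its frozen field.
Taylor's formula and Step 1 give
\[
\Pi(\Phi)=\F_\alpha\psi+O(\psi^2),\qquad \Pi'(\Phi)=\F_\alpha\circ\L_W+O(\psi),
\]
where the second error refers to the coefficients.
Since $\Pi'(\Phi)$ is globally defined, $(\F_\alpha-\F_\beta)\circ\d_u=O(\psi)$ on the overlap of two boxes.
Composition with $\d_u$ on the right only relabels the coefficients, so $\F_\alpha-\F_\beta=O(\psi)$.

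Let $\F:=\sum\chi_\alpha\F_\alpha$ for a partition of unity $\chi_\alpha$.
Then $\F=\F_\alpha+O(\psi)$ and $\F^\dagger=\F_\alpha^\dagger+O(\psi)$ in each box.
By \eqref{eq: Noether} and \eqref{eq: symmetric part},
\[
0=\int_\H\psi\cdot\F\psi+O(\psi^3)
=\frac12\int_\H\psi\cdot(\F+\F^\dagger)\psi+O(\psi^3)
=\int_\H Q(q^{(0)},q^{(0)})\,\mu+O(\psi^3). \qedhere
\]
\end{proof}

\begin{remark}
In general relativity, Lemma \ref{le: Einstein} gives $Q(q^{(0)},q^{(0)})=2\big((\tr K)^2-|K|^2-|V\phi|^2\big)$.
Lemma \ref{le: flux} is then the integrated Raychaudhuri equation, and holds without an error term.
\end{remark}

\subsection{Finishing the proof}

\begin{lemma}[The case $k=0$]\label{le: level zero}
For large $j$ we have $\Psi_0=0$.
\end{lemma}

\begin{proof}
Let $\delta:=\|q^{(0)}\|_{L^2}+\|\L_V\omega\|_{L^2}$, which tends to $0$ by \eqref{eq: small}.
Since $b^{(0)}=(2-\d_u)\L_V\omega$, it suffices to show that $\delta=0$ for large $j$.
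Otherwise, pass to a subsequence with $\delta>0$.

Write $f\preceq\delta^p$ if, for all $r$ and $\eta>0$, we have $\|f\|_{C^r}\leq C\delta^{p-\eta}$ for large $j$.
Each level is bounded in every $C^N$ as $j\to\infty$.
Moreover, for all $r$ and $\theta\in(0,1)$ there is an $N$ for which the interpolation inequality
\[
\|f\|_{C^r}\leq C\|f\|_{L^2}^{1-\theta}\|f\|_{C^N}^{\theta}
\]
holds.
To prove $f\preceq\delta^p$ for a component $f$ of a level, it is therefore enough to prove the corresponding bounds in $L^2$ or in $C^0$.

In particular $\Psi_0\preceq\delta$.
If $\Psi_l\preceq\delta$ for $l<k$, then Lemma \ref{le: induction} gives first $q^{(k)},a^{(k-1)}\preceq\delta$ and then $b^{(k)}\preceq\delta$.
By induction,
\[
\|\psi\|_m\leq C\delta^{1-\eta}
\]
for all $m$ and $\eta>0$.

Since $\H_0$ is regular and connected, we have $|q|^2\leq\pm C\,Q(q,q)+C'P(q)^2$ on $\H$, with a fixed sign.
Lemmas \ref{le: constraints} and \ref{le: flux} now imply that
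\[
\|q^{(0)}\|_{L^2}^2\leq C\|\psi\|_m^3+C\|\psi\|_m^4 .
\]
Hence $q^{(0)}\preceq\delta^{3/2}$.
The second estimate of Lemma \ref{le: constraints} gives $\L_V\omega\preceq\delta^{3/2}$ as well.
Thus $\delta\leq C\delta^{4/3}$, which is impossible for positive $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: asymptotic}]
The horizon exists and is unique by Lemma \ref{le: persistence}.
Fix $j\geq j_0$ so large that Lemma \ref{le: level zero} applies.
Then $K=0$, so $\H$ is totally geodesic.
Applying Lemma \ref{le: persistence} to this horizon, we see that $(\H,V)$ is smooth, and hence so is $W$.
Lemma \ref{le: induction} now applies to this fixed solution for all $k$, and gives $\Psi_k=0$ by induction.
Thus $\L_W\Phi$ vanishes to infinite order on $\H$.
The horizon is regular for large $j$, because $P$, $Q$ and $S$ converge to the corresponding forms of $\Phi_0$.
\end{proof}

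\section{Existence of a Killing vector field}\label{sec: Killing}

The passage from a formal to a true Killing vector field on an analytic manifold is classical \cite{Nom}.
We include the argument, which applies to any asymptotic Killing horizon of an analytic field.

\begin{proof}[Proof of Theorem \ref{thm: Killing}]
Since $\L_Wg$ vanishes to infinite order on $\H$, so does the difference of the two sides of
\begin{equation}\label{eq: Killing transport}
\n^2_{X,Y}W=R(X,W)Y .
\end{equation}
For $p\in\H$ define $W^p(\exp_pX):=J_X(1)$, where $J_X$ is the Jacobi field along $s\mapsto\exp_p(sX)$ with $J_X(0)=W|_p$ and $J_X'(0)=\n_XW$.
This vector field is analytic near $p$.
By \eqref{eq: Killing transport}, $W$ solves the same Jacobi equations to infinite order at $p$, so $W^p$ and $W$ have the same Taylor series there.
The analytic field $\L_{W^p}\Phi$ therefore vanishes.

Along curves in $\H$, \eqref{eq: Killing transport} is a linear ordinary differential equation satisfied by both $(W,\n W)$ and $(W^p,\n W^p)$.
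So these pairs agree on $\H$ near $p$.
A Killing vector field is determined by its $1$-jet at a point.
Hence the $W^p$ fit together to an extension of $V$ which preserves $\Phi$ near $\H$.
By Lemma \ref{le: metric}, this extension is $W$.
\end{proof}

The next proof follows the idea of \cite{HIW,MI08} of passing to the closure of a group of isometries.

\begin{proof}[Proof of Corollary \ref{cor: axisymmetry}]
Apply Theorems \ref{thm: asymptotic} and \ref{thm: Killing} on $(\R/\mathbb Z)\times Y$ and lift the result to $M$.
By uniqueness $(\H,V)$ is $T$-invariant, and $V\tau>0$ by closeness.
Shrink $t_0$ so that $\L_W\Phi=0$ on $U$.
The construction of $U$ is natural, so the flows of $T$ and $W$ are both of the form $(t,x)\mapsto(t,f(x))$.

These flows commute and preserve the Riemannian metric $g|_\H+\omega\otimes\omega$ on $\H$.
Let $G$ be the closure of the group they generate in its isometry group.
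This is a connected abelian Lie group acting properly on $\H$.
Isometries converge with all derivatives, so $G$ acts on $U$ by $(t,x)\mapsto(t,f(x))$ and preserves $\Phi$.

The flow of $T$ is proper and cocompact on $\H$, so it is a closed cocompact subgroup $\R\subset G$.
Hence $G=\R\times\mathbb T^N$, and $W=cT+Z$ with $Z$ in the Lie algebra of $\mathbb T^N$.
Since $\tau\to\infty$ along the orbits of $V$, whereas the orbits of $\mathbb T^N$ are compact, we have $c>0$.
If $N=0$, then $T$ is a multiple of $V$ on $\H$.

Finally, on a simply connected analytic manifold, a Killing vector field on a connected open subset extends globally \cite{Nom}.
The extension preserves $\phi$ by analyticity.
\end{proof}

\begin{remark}
The hypersurface $\H$ is the event horizon whenever the latter stays near $\H_0$.
To see this, let $V$ be future directed.
By \eqref{eq: metric} we have $g^{-1}(dt,dt)=-2t+O(t^2)$.
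So, for a $t_0$ depending only on $\Phi_0$, the level sets of $t$ in $U$ are spacelike for $t>0$ and timelike for $t<0$.
Suppose that the black hole region $\mathcal B$, which is a closed $T$-invariant future set, contains $\{t=t_0\}$ and misses $\{t=-t_0\}$.
A future directed causal curve starting at $t>0$ can leave $U$ only through $\{t=t_0\}$, so $\{t\geq0\}\subset\mathcal B$.
The minimum of $t$ on $\mathcal B\cap U$ is attained, and it is not negative, since otherwise a future directed timelike curve would decrease it.
Hence $\mathcal B\cap U=\{t\geq0\}$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor: branches}]
Let $\varphi_s$ be the flow of $X_\epsilon$ and put
\[
f_\epsilon:=\int_0^\infty\exp\Big(-\int_{-s}^0\kappa_\epsilon\circ\varphi_{s'}\,ds'\Big)\,ds .
\]
This is the unique continuous solution of $X_\epsilon f+\kappa_\epsilon f=1$, and it depends continuously on $\epsilon$.
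So $V_\epsilon:=f_\epsilon X_\epsilon$ is the only generator with $\n_VV=V$.
If $\H_\epsilon$ is totally geodesic, then $d\varphi_s$ grows at most linearly.
All higher derivatives of $\varphi_s$ then grow at most polynomially, and $V_\epsilon$ is smooth.

Let $\epsilon_*$ be the supremum of those $\epsilon'$ for which $\H_\epsilon$ is an asymptotic Killing horizon for all $\epsilon\leq\epsilon'$.
By continuity $\H_{\epsilon_*}$ is totally geodesic, so Lemma \ref{le: persistence} applies to $(\H_{\epsilon_*},V_{\epsilon_*})$.
For $\epsilon$ near $\epsilon_*$, the set $V_\epsilon(\H_\epsilon)$ is a union of complete orbits in $O$.
It is therefore the horizon provided by that lemma.
In particular, the jets of $\psi$ along $\H_\epsilon$ converge as $\epsilon\to\epsilon_*$.
By Lemma \ref{le: metric}, $\H_{\epsilon_*}$ is an asymptotic Killing horizon.
If it were regular and $\epsilon_*<1$, Theorem \ref{thm: asymptotic} would contradict the definition of $\epsilon_*$.
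The last assertion follows from the proof of Theorem \ref{thm: Killing}.
\end{proof}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\setcounter{lemma}{0}

Here we derive the form of the principal symbol used in Section \ref{sec: frozen}.
The field is not required to solve any equation.
General covariance gives $\D_\Phi(\L_X\Phi)=\L_X\E(\Phi)$ for every vector field $X$.
The right side contains no third derivatives of $X$, so
\begin{equation}\label{eq: gauge}
\sigma(\xi,\xi)(\xi\otimes\zeta+\zeta\otimes\xi,\ \cdot\,)=0
\end{equation}
for all covectors $\xi$ and $\zeta$.

\begin{lemma}\label{le: symbol}
Assume that $g=-2\,d\rho\,dv+\gamma$ at a point, and that $\sigma$ is invariant there under the boosts of the $(v,\rho)$-plane.
Then, for $\xi=y\,d\rho+z\,dv$, the quadratic form $\sigma(\xi,\xi)(h,h)$ has the form \eqref{eq: symbol}.
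\end{lemma}

\begin{proof}
Write $h_v=(h_{vi})$, $h_\rho=(h_{\rho i})$ and $q=q(h)$.
The variables $y$ and $z$ have weights $-1$ and $1$, and every monomial has total weight zero.
Hence
\begin{align*}
\sigma(\xi,\xi)(h,h)
&=y^2\big[2h_{vv}(P(q)+c_1h_{v\rho})+S(h_v,h_v)\big]\\
&\quad+z^2\big[2h_{\rho\rho}(P'(q)+c_2h_{v\rho})+S'(h_\rho,h_\rho)\big]\\
&\quad+yz\big[2Q(q,q)+2h_{v\rho}P''(q)+c_3h_{v\rho}^2+2c_4h_{vv}h_{\rho\rho}+2S''(h_v,h_\rho)\big].
\end{align*}
Equation \eqref{eq: gauge} with $\zeta=dx^i$ gives $S''=-S$ and $S'=S$.
With $\zeta=dv$, which changes $h_{vv}$ by $2z$ and $h_{v\rho}$ by $y$, it gives
\[
P''=-2P,\qquad c_1=0,\qquad c_3=-2c_1,\qquad c_2=-2c_4 .
\]
With $\zeta=d\rho$ it gives in the same way $P''=-2P'$ and $c_2=0$.
So all the $c_i$ vanish and $P'=P$, which proves the claim.
\end{proof}

\begin{lemma}\label{le: Einstein}
For $\Lag=(\mathrm{Scal}-|d\phi|^2-\mathcal U(\phi))\,|\det g|^{1/2}$, with any potential $\mathcal U$, every asymptotic Killing horizon is regular.
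\end{lemma}

\begin{proof}
Let $f$ denote the scalar part of $h$.
We have
\[
\sigma(\xi,\xi)(h,h)=-h^{ab}\big(r_{ab}-\tfrac12g_{ab}\tr r\big)+2g^{-1}(\xi,\xi)|f|^2,
\]
where
\[
r_{ab}=\tfrac12\big(\xi^c\xi_ah_{cb}+\xi^c\xi_bh_{ca}-\xi^c\xi_ch_{ab}-\xi_a\xi_b\tr h\big)
\]
is the symbol of the linearised Ricci tensor.
Choose linear coordinates with $d\rho=\nu$, $dv=\omega$ and $g=-2\,d\rho\,dv+\gamma$, and let $\xi=y\,d\rho+z\,dv$.

If $h=q=(\bar q,f)$, the non-zero components of $r$ are
\[
r_{ik}=yz\,\bar q_{ik},\qquad
(r_{\rho\rho},r_{v\rho},r_{vv})=-\tfrac12(y^2,yz,z^2)\tr\bar q .
\]
If $h=2b_i\,dv\,dx^i$ and $\xi=d\rho$, they are $r_{\rho i}=-\frac12b_i$.
Therefore
\[
P(q)=\tfrac12\tr\bar q,\qquad
Q(q,q)=\tfrac12\big((\tr\bar q)^2-|\bar q|^2\big)-2|f|^2,\qquad
S(b,b)=-|b|^2 .
\]
So $S$ is non-degenerate, $P\neq0$, and $Q$ is negative definite on $\ker P$.
\end{proof}

\end{document}
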